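\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}[mydef]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{lemma}[mydef]{Lemma}
\newtheorem{cor}[mydef]{Corollary}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Ha}{H_{\mathrm{amb}}}
\newcommand{\Hp}{H_{\mathrm{prim}}}

\begin{document}
\title{Quantum Steenrod operations and tautological classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a closed semipositive symplectic manifold and $p$ any prime. To a mod $p$ cohomology class $b$ of $X$ we attach a class $\kappa(b)$ on compactified spaces of parametrized holomorphic spheres. We show that the quantum Steenrod operation $Q\Sigma_b$ is obtained by integrating the classical Steenrod power of $\kappa(b)$. Unlike Chen's description through the Fukaya category, this formula holds on all of quantum cohomology without a generation hypothesis. In degree two, it proves for every closed semipositive manifold the conjecture of Etingof and Lee that $Q\Sigma_b$ is the $p$-curvature of the quantum connection. We also obtain formulae for classes of higher degree. As an application, we compute the operations on Fano complete intersections in closed form, which makes Chen's computation for the intersection of two quadrics in $\CP^5$ unconditional.
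\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $X$ be a closed symplectic manifold and $p$ a prime. The quantum Steenrod operation $Q\Sigma_b$ of a class $b\in H^*(X;\F)$ \cite{Fuk,Wil,SW} is a $\Z/p$-equivariant count of holomorphic spheres with an input at $0$, an output at $\infty$, and a copy of $b$ at each $p$-th root of unity. The differential equation of Seidel and Wilkins computes these counts in low degrees. It no longer determines them once a curve class divisible by $p$ can contribute. Two approaches go beyond that range.
\begin{enumerate}[label=\arabic*)]
\item \emph{The Fukaya category.} For $X$ monotone and $p$ odd, Chen \cite[Theorem 1.2]{Che1} proved that
\begin{equation}\label{eq:chen}
Q\Sigma_b\big(OC^{\Z/p}(\sigma)\big)=OC^{\Z/p}\big(CO(b)\cap^{\Z/p}\sigma\big)
\end{equation}
for every class $\sigma$ in the $\Z/p$-equivariant Hochschild homology of the Fukaya category. This identifies $Q\Sigma_b$ with an algebraic power operation, but only on the image of the open-closed map. To use it, one needs enough Lagrangians and a description of their category in characteristic $p$. For instance, the computation in \cite[Proposition 5.3]{Che1} assumes a conjectural equivalence of Fukaya categories.

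\item \emph{The $p$-curvature.} For $b$ of degree two, Etingof and Lee conjectured that $Q\Sigma_b$ is the $p$-curvature of the quantum connection, and Lee proved this for the Springer resolution \cite{Lee}. The conjecture is formulated for closed semipositive manifolds in \cite[Conjecture 1.25]{Rez}. The following general cases are known.
\begin{itemize}
\item $X$ is monotone and $b=c_1(X)$. This is due to Pomerleano and Seidel \cite[Proposition 1.7]{PS}, after Chen \cite{Che2} had proved it up to a nilpotent error.
\item $X$ is a Calabi--Yau threefold. This is due to Bai, Lee and Pomerleano \cite[Theorem 1.5]{BLP}.
\item $X$ is Calabi--Yau, $p$ is large, and the Fukaya category satisfies a list of assumptions which includes nondegeneracy. This is due to Rezchikov \cite{Rez}, whose proof goes through approach 1).
\end{itemize}
There are also analogues for $\Z/2$-graded dg algebras \cite{Che3} and for an abstract class of TQFTs \cite{Sei}.
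\end{enumerate}
We give a counterpart of \eqref{eq:chen} in which the Hochschild complex is replaced by the cohomology of a moduli space of spheres, and the equivariant cap product by the classical Steenrod power. It holds on all of quantum cohomology, for all primes, and without monotonicity. The conjecture in 2) follows from it.

\subsection{The main formula}
Throughout, $(X,\omega)$ is closed, connected, of dimension $2n$ and \emph{semipositive}: a spherical class $A$ with $\omega(A)>0$ and $c_1(A)\geq 3-n$ has $c_1(A)\geq0$. This is the setting of \cite{SW}, and it includes all monotone and all Calabi--Yau manifolds. Cohomology has coefficients in $\F$ unless stated otherwise, $\beta$ is the Bockstein, and $(\cdot,\cdot)$ is the Poincar\'e pairing. We write $H^*(B\Z/p)=\F[t,\theta]$, with $|\theta|=1$ and $\beta\theta=t$. Thus $\theta^2=0$ for odd $p$, and $\theta^2=t$ for $p=2$.

Let $\Lambda$ be the ring of series $\sum c_Aq^A$ with $c_A\in\F$, where $A\in H_2(X;\Z)$ is zero or has positive area, and only finitely many terms lie below any given area. The quantum product on $H^*(X;\Lambda)$ is written $\star$. The operation $Q\Sigma_b$ is an endomorphism of $H^*(X;\Lambda)[[t,\theta]]$. Its $q^0$ term is the cup product with the classical total Steenrod power $St(b)$. With the convention $Q\Sigma_{q^Ab}=q^{pA}Q\Sigma_b$, one has the quantum Cartan relation \cite[Proposition 4.8]{SW}
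\begin{equation}\label{eq:cartan}
Q\Sigma_b\circ Q\Sigma_{b'}=(-1)^{|b||b'|p(p-1)/2}\,Q\Sigma_{b\star b'}.
\end{equation}

Compactify the space of holomorphic maps $\CP^1\to X$ in class $A$ by letting their graphs degenerate as cycles in $\CP^1\times X$. The circle acts by rotating $\CP^1$. Integrating $[0]\times b$ over the cycles gives an $S^1$-equivariant class $\kappa(b)$ of degree $|b|$ on the compactification. If $\alpha$ is a polynomial in $t$, $\theta$ and Steenrod operations of such classes, we obtain an operator
\begin{equation}\label{eq:bracket}
\langle\alpha\rangle(x)=\sum_A q^A\,(\ev_\infty)_!\big(\alpha\cup\ev_0^*x\big).
\end{equation}
Section 3 gives the precise definition, using perturbed equations over finite-dimensional approximations of $BS^1$.

\begin{thm}\label{thm:main}
For every prime $p$ and every $b\in H^*(X)$,
\begin{equation}\label{eq:main}
Q\Sigma_b=\big\langle St(\kappa(b))\big\rangle .
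\end{equation}
More generally, $Q\Sigma_{b_1}\circ\cdots\circ Q\Sigma_{b_r}=\langle St(\kappa(b_1))\cdots St(\kappa(b_r))\rangle$.
\end{thm}

The idea is to slide the $p$ roots of unity radially to $0$. This cannot be done with evaluation maps, because evaluation at a moving point is discontinuous where a bubble forms. Integration over cycles does not have this defect. It gives a class on the whole product of the compactified moduli space with $\CP^1$.

For the hyperplane class of projective space, $\kappa(b)$ is the class on the graph space that Givental used to represent the quantum connection \cite{Giv}, and our treatment of degree two classes is inspired by his. Bai and Lee \cite{BL} have proved a $K$-theoretic analogue of the $p$-curvature conjecture for quasimaps. The construction of $\kappa(b)$ in arbitrary degree is in the spirit of Almgren's work on spaces of cycles \cite{Alm} and of Donaldson's $\mu$-classes \cite{DK}.

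\subsection{Relation to the quantum connection}
For $a\in H^2(X)$, set $\partial_aq^A=a(A)q^A$ and $\nabla_a=t\partial_a+a\,\star$.

\begin{thm}\label{thm:pcurv}
For every closed semipositive $X$, every prime $p$ and every $a\in H^2(X;\F)$,
\begin{equation}
Q\Sigma_a=\nabla_a^p-t^{p-1}\nabla_a+t^{p-2}\theta\,(\beta a)\star .
\end{equation}
In particular, if $a$ is the reduction of an integral class, then $Q\Sigma_a$ is the $p$-curvature $\Psi_a=\nabla_a^p-t^{p-1}\nabla_a$.
\end{thm}

Torsion in $H^*(X;\Z)$ is allowed. Substituting into \eqref{eq:cartan} and \eqref{eq:chen} gives the two parts of the next statement. The first extends \cite[Corollary 1.8]{PS}.

\begin{cor}
Let $a,a_1,\dots,a_k$ be reductions of integral classes of degree two.
\begin{enumerate}[label=\arabic*)]
\item Every polynomial relation among $a_1,\dots,a_k$ in $(H^*(X;\Lambda),\star)$ holds among $\Psi_{a_1},\dots,\Psi_{a_k}$ after replacing each $q^A$ by $q^{pA}$.
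\item If $X$ is monotone and $p$ is odd, then $OC^{\Z/p}(CO(a)\cap^{\Z/p}\sigma)=\Psi_a(OC^{\Z/p}(\sigma))$ for all $\sigma$.\qed
\end{enumerate}
\end{cor}

\subsection{Classes of higher degree}
For $r\geq1$ and classes $b_i$ of even degree, define an operator $G(b_1,\dots,b_r)$ by ordinary genus zero Gromov--Witten invariants:
\begin{equation}\label{eq:G}
\big(G(b_1,\dots,b_r)x,y\big)=\sum_Aq^A\sum_{i=0}^{r-1}t^i\,GW_A\big(b_1,\dots,b_r,x,y;\psi^{r-1-i}\big).
\end{equation}
Here $\psi\in H^2(\overline M_{0,r+2})$ is the cotangent class on Deligne--Mumford space at the point carrying $y$. Write $G_r(b)$ when all $b_i$ equal $b$. Let $I\subset\F[t,\theta]$ be the ideal $(t^{p-1},t^{p-2}\theta)$.

If $X$ is monotone, we may set $q=1$ and extend scalars to a field $\mathbf k$ of characteristic $p$. As usual, $Q\Sigma_b$ is then additive and Frobenius-linear in $b$.

\begin{thm}\label{thm:higher}
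\begin{enumerate}[label=\arabic*)]
\item For every $b\in H^*(X)$ of even degree, $Q\Sigma_b\equiv G_p(b)$ modulo $I$.
\item Let $X$ be monotone and let $e\in QH^{\mathrm{even}}(X,\mathbf k)$ be an idempotent. Then $Q\Sigma_e\equiv G_{p^{j+1}}(e)$ modulo $I^{p^j}$ for every $j\geq0$. Hence $Q\Sigma_e=\lim_{j\to\infty}G_{p^j}(e)$ in the $t$-adic topology.
\end{enumerate}
\end{thm}

The exponent $p-1$ in part 1) is optimal, as Theorem \ref{thm:pcurv} shows. In the monotone case, the two theorems express $Q\Sigma_b$ by ordinary Gromov--Witten invariants for all $b$ in the subalgebra generated by $H^2$ and the idempotents. If $\mathbf k$ is algebraically closed and $QH^*(X,\mathbf k)$ is semisimple, this is the whole algebra. The next result reaches classes which in general lie outside that subalgebra. We write $QSt(b)=Q\Sigma_b(1)$.

\begin{thm}\label{thm:ci}
Let $X\subset\CP^N$ be a smooth complete intersection of complex dimension $n\geq3$ and degrees $d_1,\dots,d_{N-n}\geq2$, with Fano index $\iota=N+1-\sum d_i\geq1$. Let $p$ be an odd prime dividing no $d_i$, and let $q$ correspond to the class of a line. Then for every primitive class $\gamma\in H^n(X)$,
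\begin{equation}\label{eq:ci}
QSt(\gamma)=\Bigg(\sum_{k=0}^{p-1}\frac{\prod_i(d_ik)!}{(k!)^{N+1}}\,\frac{q^k}{t^{\iota k}}\Bigg)St(\gamma).
\end{equation}
Together with Theorem \ref{thm:pcurv} and \eqref{eq:cartan}, this determines all quantum Steenrod operations of $X$.
\end{thm}

For two quadrics in $\CP^5$, this proves the formula of \cite[Proposition 5.3]{Che1} without the hypothesis made there, and gives all its coefficients.

\begin{rmk}
Theorem \ref{thm:main} holds for every $b$. However, for a general class of degree at least three, we do not reduce all the terms $\langle P^i\kappa(b)\rangle$ of \eqref{eq:main} to ordinary Gromov--Witten invariants. We also do not treat the noncompact torus-equivariant setting of \cite{Lee}.
\end{rmk}

\subsection*{Organization}
Section 2 collects the topological constructions that we need. Section 3 defines the tautological classes and compares them with incidence conditions. Theorems \ref{thm:main}, \ref{thm:pcurv} and \ref{thm:higher} are proved in section 4, and Theorem \ref{thm:ci} in section 5.

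\section{Topological preliminaries}
We recall Steenrod's construction with supports and two kinds of integration. Spaces are locally compact and metrizable, and $H^*$ denotes sheaf cohomology, which agrees with \v Cech cohomology. For a closed subset $Z\subset Y$, cohomology with supports is the group $H^m_Z(Y)=\mathrm{Hom}((\F)_Z,\F[m])$ of morphisms in the derived category of sheaves of $\F$-vector spaces. A cup product is supported on the intersection of the supports of its factors.

\subsection{The norm}
Let $\rho:\tilde Y\to Y$ be a principal $\Z/p$-covering. For a complex $\mathcal E$ of sheaves on $\tilde Y$, the complex $\bigotimes_{g\in\Z/p}g^*\mathcal E$ is equivariant, so it descends to $Y$. This construction preserves quasi-isomorphisms, and therefore defines a non-additive functor of derived categories, cf.\ \cite{Lon}. It sends $\F[m]$ to $\F[pm]$, because the sign of a $p$-cycle is $1$ in $\F$. It sends $(\F)_Z$ to $(\F)_{Z'}$, where $Z'=\{y:\rho^{-1}(y)\subset Z\}$. We obtain the \emph{norm}
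\begin{equation}\label{eq:norm}
\Nm:H^m_Z(\tilde Y)\longrightarrow H^{pm}_{Z'}(Y),
\end{equation}
which commutes with pullback of coverings and with enlarging $Z$. For the identity covering we put $\Nm=\mathrm{id}$.

By Steenrod's definition of the total power \cite[Chapter VII]{SE},
\begin{equation}\label{eq:normSt}
\Nm(\rho^*c)=St(c)\qquad\text{for }c\in H^*(Y),
\end{equation}
where $t$ and $\theta$ are read as the characteristic classes of $\rho$. For $|c|=2k$ one has
\begin{equation}\label{eq:St}
St(c)=c^p+\sum_{i=0}^{k-1}(-t^{p-1})^{k-i}\big(P^ic-t^{-1}\theta\,\beta P^ic\big),
\end{equation}
with $P^i=Sq^{2i}$ if $p=2$. In particular, $St(c)\equiv c^p$ modulo $I$.

\subsection{Integration over a family of cycles}
Let $\pi:\Gamma\to Y$ be a proper map whose fibres have no integral cohomology above degree two. By proper base change, the stalk of $R^i\pi_*\Z$ at $y$ is $H^i(\Gamma_y;\Z)$. A \emph{weight} is a map of sheaves $w:R^2\pi_*\Z\to\Z$. It determines a morphism
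\[
R\pi_*\Z\longrightarrow R^2\pi_*\Z[-2]\xrightarrow{\ w\ }\Z[-2].
\]
Its derived tensor product with $\F$ gives, for closed $Z\subset Y$, a map
\begin{equation}\label{eq:trace}
\pi_!:H^m_{\pi^{-1}(Z)}(\Gamma)\longrightarrow H^{m-2}_Z(Y).
\end{equation}
This map is $H^*(Y)$-linear and commutes with base change. It commutes with $\beta$, because it is defined over $\Z$. For $m=2$ and $Z=Y$, it sends $c$ to the function $y\mapsto w_y(c|_{\Gamma_y})$. For a bundle of oriented $2$-spheres, weighted by their fundamental classes, it is the usual integration along the fibre.

\subsection{Fundamental classes and pseudocycles}
A subset of a manifold has \emph{dimension at most $k$} if it is covered by countably many smooth images of manifolds of dimension at most $k$. A compact set with this property has Hausdorff dimension, and hence covering dimension, at most $k$. Its cohomology therefore vanishes above degree $k$ \cite[Chapters VII, VIII]{HW}.

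Let $\overline M$ be compact, and let $M\subset\overline M$ be an open subset which is an oriented $d$-manifold. If $H^i(\overline M\setminus M)=0$ for $i\geq d-1$, we define
\begin{equation}\label{eq:int}
\int_{\overline M}:\ H^d(\overline M)\cong H^d_c(M)\longrightarrow\F .
\end{equation}
Similarly, let $f:M\to Y$ be a $d$-dimensional pseudocycle in a closed manifold, so that its limit set $\Omega$ has dimension at most $d-2$. Then $H^d(Y)\cong H^d_c(Y\setminus\Omega)$, and $f$ is proper over $Y\setminus\Omega$. Pulling back and integrating defines $\int_fc$ for $c\in H^d(Y)$.

Every class in $H^m(Y)$ lifts to $H^m_B(Y)$, where $B$ is the codimension $m$ skeleton of any smooth triangulation. Indeed, $Y\setminus B$ retracts to a complex of dimension $m-1$. For $m=d$ and $B$ in general position, $\int_fc$ is a weighted count of the finite set $f^{-1}(B)$. It is thus the usual intersection number of $f$ with a mod $p$ cycle dual to $c$.

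\section{Moduli spaces and tautological classes}
In sections 3.1 and 3.2 we set up the moduli spaces and their compactifications. The classes $\kappa(b)$ and the operators \eqref{eq:bracket} are defined in sections 3.3 and 3.4. Section 3.5 contains the comparison on which the rest of the paper is based.

\subsection{Families of spheres}
Fix a generic compatible almost complex structure $J$ on $X$. We use the following facts from \cite[Chapter 6]{MS}.
\begin{enumerate}[label=J\arabic*)]
\item Every $J$-holomorphic sphere has $c_1\geq0$.
\item The simple genus zero stable maps of class $B\neq0$ with $k$ marked points, modelled on a fixed tree, form a manifold of dimension at most $2n+2c_1(B)+2k-6$.
\item Every nonconstant genus zero stable map has an underlying simple stable map with the same image and the same values at the marked points. Its cycle is obtained from that of the simple map by giving the components positive multiplicities.
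\end{enumerate}

Let $S$ be a closed oriented manifold and $\ell\to S$ a complex line bundle. Put $t=c_1(\ell)$. Adding a point at infinity to each fibre gives a $\CP^1$-bundle $P\to S$ with sections $0$ and $\infty$. We have $P\setminus\infty=\ell$ and $P\setminus0=\ell^{-1}$. The tautological section of the pullback of $\ell$ has a simple zero along $0$ and a simple pole along $\infty$, so
\begin{equation}\label{eq:zeroinf}
[0]-[\infty]=t\in H^2(P).
\end{equation}
An \emph{inhomogeneous term} $\nu$ is a smooth family of complex antilinear maps $T_zP_s\to T_xX$, for $s\in S$, $z\in P_s$ and $x\in X$. For $A\in H_2(X;\Z)$ let
\begin{equation}
\M=\{(s,u):\ s\in S,\ u:P_s\to X,\ \bar\partial_Ju=\nu(\cdot,u),\ [u]=A\}.
\end{equation}
Its expected dimension is $d=\dim S+2n+2c_1(A)$.

\begin{mydef}
A \emph{marking} is a disjoint union $D=D_1\sqcup\dots\sqcup D_r$, $r\geq0$, where each $D_i\to S$ is the identity or a principal $\Z/p$-covering, together with a smooth map $j:D\to P$ over $S$. We impose two conditions.
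\begin{itemize}
\item Each $j(D_i)$ is disjoint from at least one of the sections $0,\infty$.
\item For each $k\geq1$, consider the set of $s$ for which the $\deg D+2$ points $0,\infty,j(z)$, $z\in D_s$, occupy at most $\deg D+2-k$ positions. This set lies in a finite union of submanifolds of codimension at least $2k$.
\end{itemize}
We write $X^D\to S$ for the bundle with fibre $X^{D_s}$.
\end{mydef}
By transversality, generic smooth sections of $\ell$ and of $\ell^{-1}$ form a marking.

\subsection{Compactification by cycles}
The graph of a solution $u$ is holomorphic for a tame almost complex structure on $P_s\times X$ determined by $J$ and $\nu$. The projection to $P_s$ is holomorphic. Hence a genus zero stable map to $P_s\times X$ in class $[P_s]+A$ consists of the graph of one solution, together with trees of $J$-holomorphic spheres in finitely many fibres $\{z\}\times X$.

Let $C$ be the current of integration over such a stable map. It is a sum of distinct simple curves with positive multiplicities. The current determines these curves and multiplicities, since each of finitely many distinct simple curves has an embedded point lying on none of the others \cite[Sections 2.4, 2.5]{MS}.

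Define $\Mb$ to be the set of tuples $m=(s,C,x_0,x_\infty)$, where $C$ is such a current and $(0,x_0)$, $(\infty,x_\infty)$ lie on its support $\Gamma_m\subset P_s\times X$. Integrating a countable dense set of $2$-forms on $P\times X$ embeds $\Mb$ in $S\times X^2\times\mathbb R^{\mathbb N}$. We give it the induced topology, and denote the projection by $\ev:\Mb\to S\times X^2$.

By Gromov compactness \cite[Chapter 5]{MS}, every sequence of these stable maps has a convergent subsequence. Along such a subsequence:
\begin{enumerate}[label=G\arabic*)]
\item the currents converge weakly, and the images converge in the Hausdorff metric;
\item for every open neighbourhood $U\subset P\times X$ of the image of the limit, the maps eventually lie in $U$ and are homologous in $U$ to the limit.
\end{enumerate}
By G1), $\Mb$ is a Hausdorff quotient of the compact space of stable maps with chosen $x_0,x_\infty$, and
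\[
\Gamma=\{(m,z,x):(z,x)\in\Gamma_m\}\subset\Mb\times P\times X
\]
is compact. The stable maps without bubbles form an open saturated subset on which the quotient map is injective. Thus $\M$ is an open subspace of $\Mb$. Put $\partial\Mb=\Mb\setminus\M$.

Given a marking $D$, a \emph{decoration} of $m$ is a choice of points $x_z\in X$, for $z\in D_s$, with $(j(z),x_z)\in\Gamma_m$. A point of $\M$ has exactly one decoration. Together with $x_0,x_\infty$, it defines a map $\ev_D:\M\to X^D\times X^2$.

\begin{lemma}\label{lem:dim}
For generic $\nu$, the space $\M$ is an oriented $d$-manifold. Moreover, for any smooth $2$-forms $\eta_1,\dots,\eta_h$ on $P\times X$, the set of points
\[
\Big((x_z)_{z\in D_s},x_0,x_\infty,\int_C\eta_1,\dots,\int_C\eta_h\Big)\in X^D\times X^2\times\mathbb R^h
\]
coming from decorated points of $\partial\Mb$ has dimension at most $d-2$. One may require $\nu$ to vanish near the sections $0$ and $\infty$.
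\end{lemma}
\begin{proof}
A point of $\partial\Mb$ consists of a solution $u$ in some class $A_0$ and nonconstant trees over distinct points $z_1,\dots,z_l\in P_s$, with $l\geq1$. Let $k_i\geq0$ be the number of the $\deg D+2$ special points that lie at $z_i$. Mark the $i$-th tree by its attaching point and by the corresponding $k_i$ points among $x_0,x_\infty,x_z$, inserting constant components if necessary. The remaining points among $x_0,x_\infty,x_z$ are determined by $u$. By J3), we may replace the $i$-th tree by a simple stable map, of class $B_i$, and record the multiplicities as discrete data. By J1), $c_1(A_0+\sum B_i)\leq c_1(A)$.

There are countably many types of such data. For each type, the equation for $u$ and the conditions matching $u(z_i)$ with the attaching points are transverse for generic $\nu$. Indeed, a graph is embedded, so variations of $\nu$ produce arbitrary variations of the equation on an open subset of $P_s$. By unique continuation, the universal linearized operator is then surjective, even with the values at $z_1,\dots,z_l$ prescribed; cf.\ \cite[Section 3.4]{MS}. The Sard--Smale theorem applies. The open subset can be chosen away from $0$ and $\infty$.

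By J2), the $i$-th tree and its matching condition contribute at most $2c_1(B_i)+2k_i-4$ to the dimension. If $k_i=0$, the position of $z_i$ contributes $2$ more. By the definition of a marking, $s$ lies in a submanifold of codimension at least $\sum_{k_i>0}2(k_i-1)$. The total dimension is therefore at most
\[
\dim S+2n+2c_1\Big(A_0+\sum B_i\Big)-2l\leq d-2 .
\]
The points $x_z,x_0,x_\infty$ and the integrals $\int_C\eta_i$ are smooth functions on these manifolds. Finally, $\M$ is oriented by the orientation of $S$ and the canonical orientation of the determinant line of a Cauchy--Riemann operator.
\end{proof}

We call $\nu$ \emph{regular} if all the transversality conditions in this proof hold. Two regular terms can be joined by a generic path, for which the same conclusions hold with all dimensions raised by one.

For regular $\nu$, the lemma with $h=0$ shows that $\ev_D$ is a pseudocycle. It also shows that $\partial\Mb$ is an inverse limit of compact sets of dimension at most $d-2$, namely its projections to $S\times X^2\times\mathbb R^h$. By continuity of \v Cech cohomology,
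\begin{equation}\label{eq:bdry}
H^i(\partial\Mb)=0\qquad\text{for }i\geq d-1 .
\end{equation}
So the integral \eqref{eq:int} is defined on $\Mb$.

\subsection{The classes $\kappa(b)$}
The fibres of $\pi:\Gamma\to\Mb$ have dimension at most two. Define $w_m:H^2(\Gamma_m;\Z)\to\Z$ by evaluating on the simple curves of $C$ and summing with multiplicities.

\begin{lemma}
The maps $w_m$ define a weight for $\pi$.
\end{lemma}
\begin{proof}
By continuity of \v Cech cohomology, a germ of a section of $R^2\pi_*\Z$ at $m$ comes from a class $c\in H^2(U;\Z)$, where $U$ is an open neighbourhood of $\Gamma_m$ in $P\times X$. We must show that $m'\mapsto w_{m'}(c)$ is constant near $m$. Any sequence $m_i\to m$ has a subsequence represented by stable maps which converge to a representative of $m$. By G2), $w_{m_i}(c)=w_m(c)$ far enough along that subsequence. This proves the claim.
\end{proof}

Let $E$ be a compact space with a map $j:E\to P$. Pull back the weighted family to
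\[
\pi:\Gamma\times_SE\longrightarrow\Mb\times_SE,\qquad(m,z',x,z)\longmapsto(m,z).
\]
Let $\delta$ be the pullback under $(z',j(z))$ of the Thom class of the diagonal in $P\times_SP$. A class $c\in H^*(E\times X)$ pulls back under $(z,x)$, and we define
\begin{equation}
\kappa_E(c)=\pi_!(\delta\cup c)\in H^{|c|}(\Mb\times_SE).
\end{equation}
This is natural in $E$. In particular, it applies to classes $b\in H^*(X)$. Taking for $E$ the sections $0$ and $\infty$ gives the classes
\[
\kappa(b),\ \kappa_\infty(b)\in H^{|b|}(\Mb).
\]

\begin{lemma}\label{lem:kappa}
\begin{enumerate}[label=\arabic*)]
\item A lift of $c$ to $H^*_B(E\times X)$ gives a lift of $\kappa_E(c)$ with support in
\[
\{(m,z):\ (j(z),x)\in\Gamma_m\text{ and }(z,x)\in B\text{ for some }x\in X\}.
\]
Over $\M$, this lift is the pullback of the lift of $c$ under $(s,u,z)\mapsto(z,u(j(z)))$.
\item If $j(E)$ misses $\infty$, then $\kappa_E(b)$ is the pullback of $\kappa(b)$. If $j(E)$ misses $0$, it is the pullback of $\kappa_\infty(b)$.
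\item $\beta\kappa(b)=\kappa(\beta b)$.
\item For $a\in H^2(X)$, one has $\kappa(a)=\kappa_\infty(a)+a(A)\,t$.
\end{enumerate}
\end{lemma}
\begin{proof}
1) The class $\delta\cup c$ is supported where $z'=j(z)$ and $(z,x)\in B$. The displayed set is the image of this compact set under $\pi$, so \eqref{eq:trace} gives the lift. Over $\M$, the map $\pi$ is a sphere bundle and $\delta$ is the Thom class of the section $\sigma$ given by $z'=j(z)$. Hence $\pi_!(\delta\cup c)=\pi_!\sigma_!\sigma^*c=\sigma^*c$ in cohomology with supports.

2) By naturality, $\kappa_E(b)$ is the pullback of $\kappa_P(b)\in H^*(\Mb\times_SP)$. If $j(E)$ lies in the line bundle $P\setminus\infty$, then scaling gives a homotopy over $S$ from $j$ to a map into the zero section. The other case is symmetric.

3) The class $\delta$ is integral, and $\pi_!$ commutes with $\beta$.

4) By \eqref{eq:zeroinf}, the difference $\kappa(a)-\kappa_\infty(a)$ equals $t\,\pi_!(a)$, and $\pi_!(a)=a(A)$.
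\end{proof}

\subsection{The operators $\langle\alpha\rangle$}
A \emph{tautological class} is a polynomial, with coefficients in $H^*(S)$, in Steenrod operations applied to classes $\kappa(b)$ and $\kappa_\infty(b)$. Such an expression $\alpha$ makes sense for all $A$ and $\nu$. For regular $\nu$, Poincar\'e duality defines a kernel $K_A(\alpha)\in H^*(S\times X^2)$ by
\begin{equation}\label{eq:kernel}
\int_{S\times X^2}K_A(\alpha)\cup\xi=\int_{\Mb}\alpha\cup\ev^*\xi\qquad\text{for all }\xi\in H^*(S\times X^2).
\end{equation}
Let $\mathrm{pr}_0,\mathrm{pr}_\infty:S\times X^2\to S\times X$ be the two projections. For $x\in H^*(S\times X)$ we set
\[
\langle\alpha\rangle(x)=\sum_Aq^A(\mathrm{pr}_\infty)_!\big(K_A(\alpha)\cup\mathrm{pr}_0^*x\big).
\]

\begin{lemma}\label{lem:invariance}
The class $K_A(\alpha)$ is independent of $\nu$. It commutes with pullback along a map $f:S'\to S$ of closed oriented manifolds, if $f$ is a circle bundle or an embedding of even codimension.
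\end{lemma}
\begin{proof}
A generic path of inhomogeneous terms gives a compact space $\overline{\mathcal W}$, whose open part $\mathcal W$ is an oriented cobordism between the two spaces $\M$. Tautological classes are defined on $\overline{\mathcal W}$ in the same way. Since $H^d(\overline{\mathcal W}\setminus\mathcal W)=0$, the integrand of \eqref{eq:kernel} lifts to $H^d_c(\mathcal W)$. Its integrals over the two ends therefore agree.

Let $\Mb'=\Mb\times_SS'$ be the space for the pulled back data, and $d'$ its expected dimension. Its tautological classes are pulled back from $\Mb$, by base change for \eqref{eq:trace}. If $f$ is a circle bundle, the pullback of a regular $\nu$ is regular, and the claim follows by integrating along the circles first.

If $f$ is an embedding, choose $\nu$ regular over both $S$ and $S'$. Then $\M\to S$ is transverse to $S'$. Let $\xi'\in H^{d'-|\alpha|}(S'\times X^2)$, and extend it over a closed tubular neighbourhood $T$ of $S'$. By \eqref{eq:bdry}, the class $\alpha\cup\ev^*\xi'$ vanishes on $\partial\Mb'$. By continuity it vanishes on $\partial\Mb|_T$ once $T$ is thin enough, so it lifts to $H^{d'}_c(\M|_T)$. Multiplying by the Thom class of $T$ and integrating gives
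\[
\int_{\Mb}\alpha\cup\ev^*f_!\xi'=\int_{\Mb'}\alpha\cup\ev^*\xi',
\]
which is the claim.
\end{proof}

For $A=0$, the term $\nu=0$ is regular and $\Mb=S\times X$, with $\kappa(b)=\kappa_\infty(b)=b$. If $A\neq0$ is not represented by a stable $J$-holomorphic map, then $\Mb$ is empty for $\nu=0$. Hence $\langle\alpha\rangle$ has coefficients in $\Lambda$.

Take $(S,\ell)=(\CP^N,\mathcal O(1))$ and let $N\to\infty$. By Lemma \ref{lem:invariance}, we get an endomorphism $\langle\alpha\rangle$ of $H^*(X;\Lambda)[[t]]$. Extending linearly in $\theta$, with Koszul signs, gives the operators \eqref{eq:bracket}.

\subsection{Comparison with incidence conditions}
Let $D$ be a marking and $b_1,\dots,b_r\in H^*(X)$. Let $\epsilon_i:X^D\times_SD_i\to X$ be the map that picks out the point $x_z$. Define
\begin{equation}
b_D=\prod_i\Nm(\epsilon_i^*b_i)\in H^*(X^D),\qquad \alpha_D=\prod_i\Nm\big(\kappa_{D_i}(b_i)\big)\in H^*(\Mb).
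\end{equation}
The class $\alpha_D$ is tautological, by Lemma \ref{lem:kappa} 2) and \eqref{eq:normSt}.

\begin{prop}\label{prop:compare}
For regular $\nu$ and all $\xi\in H^*(S\times X^2)$,
\begin{equation}\label{eq:compare}
\int_{\ev_D}b_D\cup\xi=\int_{\Mb}\alpha_D\cup\ev^*\xi .
\end{equation}
\end{prop}
\begin{proof}
We may assume that the integrands have degree $d$. As in section 2.3, lift each $b_i$ to $H^*_{B_i}(D_i\times X)$ and lift $\xi$ to $H^*_{B}(S\times X^2)$, where $B_i$ and $B$ are skeleta of codimension $|b_i|$ and $|\xi|$. Let $W\subset X^D\times X^2$ be the closed set defined by
\begin{equation}\label{eq:constraints}
(z,x_z)\in B_i\ \text{ for all $i$ and all }z\in(D_i)_s,\qquad(s,x_0,x_\infty)\in B.
\end{equation}
The codimensions of these conditions add up to $d$.

We first put $W$ in general position. The points appearing in \eqref{eq:constraints} are distinct points of the manifold $(D\times X)\sqcup(S\times X^2)$, and the space of such configurations is compact. So there is a finite-dimensional family of diffeomorphisms near the identity which moves the points of every configuration independently in all directions. Move the triangulations by a generic member of this family. By Sard's theorem and Lemma \ref{lem:dim}, no decorated point of $\partial\Mb$ then satisfies \eqref{eq:constraints}, and $\M$ meets these conditions transversely. Hence $Z=\ev_D^{-1}(W)$ is a finite subset of $\M$.

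By \eqref{eq:norm}, the class $b_D\cup\xi$ lifts to $H^d_W(X^D\times X^2)$. The left side of \eqref{eq:compare} is the integral of its pullback in $H^d_Z(\M)$.

By Lemma \ref{lem:kappa} 1) and \eqref{eq:norm}, the class $\alpha_D\cup\ev^*\xi$ has a lift supported on those $m\in\Mb$ which admit a decoration satisfying \eqref{eq:constraints}. This set is again $Z$. So the right side of \eqref{eq:compare} is the integral of a class in $H^d_Z(\Mb)=H^d_Z(\M)$. The two classes in $H^d_Z(\M)$ are equal, by the last assertion of Lemma \ref{lem:kappa} 1) and the naturality of the norm.
\end{proof}

\section{Quantum Steenrod operations}
In sections 4.1 and 4.2 we prove Theorem \ref{thm:main}. Section 4.3 evaluates monomials in the classes $\kappa(b)$. Theorems \ref{thm:pcurv} and \ref{thm:higher} follow in sections 4.4 and 4.5.

\subsection{Proof of the main formula}
Let $S_N=S^{2N+1}/(\Z/p)$, a circle bundle over $\CP^N$, and let $\ell$ be the pullback of $\mathcal O(1)$. The ring $H^*(S_N)$ is $\F[t,\theta]$ truncated above degree $2N+1$. The bundle $\ell^{\otimes p}$ has a tautological section of unit length. Its $p$-th roots form a principal $\Z/p$-covering $O\subset\ell$, which is a marking.

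The definition of $Q\Sigma_b$ in \cite[Section 4]{SW}, recalled in \cite[Section 3.3]{Che1}, reads as follows in our notation. An equivariant family of inhomogeneous terms on $\CP^1$ parametrized by $S^{2N+1}$ is an inhomogeneous term on $P\to S_N$. Imposing the same Morse cocycle $b$ at all roots of unity means intersecting with a cycle dual to the external power $b_O\in H^*(X^O)$. Restricting the parameter to the standard cells of $S^{2N+1}$ extracts the coefficients of $t^k$ and $t^k\theta$. Thus the $q^A$ term of $Q\Sigma_b$, truncated to $H^*(S_N)$, is the operator whose kernel $K$ satisfies
\begin{equation}\label{eq:defQ}
\int_{S_N\times X^2}K\cup\xi=\int_{\ev_O}b_O\cup\xi .
\end{equation}
The Koszul signs are those for which the $q^0$ term is $St(b)\cup-$. Our $t$ is the Euler class of the tangent line at the input. This is the choice of sign for which $Q\Sigma_b$ commutes with $\nabla_a$, as in \cite{SW}; see Remark \ref{rmk:flat}.

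\begin{proof}[Proof of \eqref{eq:main}]
Proposition \ref{prop:compare} and \eqref{eq:defQ} give $K=K_A(\alpha_O)$. Since $O$ misses $\infty$, Lemma \ref{lem:kappa} 2) shows that $\kappa_O(b)$ is the pullback of $\kappa(b)$ to the covering $\Mb\times_{S_N}O$. By \eqref{eq:normSt},
\[
\alpha_O=\Nm(\kappa_O(b))=St(\kappa(b)).
\]
By Lemma \ref{lem:invariance}, the operator associated with this class over $S_N$ is the truncation of $\langle St(\kappa(b))\rangle$. As $N$ is arbitrary, the formula follows.
\end{proof}

\subsection{The composition law}
The next statement is the usual composition law for genus zero invariants, translated by Proposition \ref{prop:compare}.

\begin{prop}\label{prop:compose}
Let $D'$ be a marking disjoint from $\infty$ and $D''$ a marking disjoint from $0$, each labelled by classes of $X$. Suppose that $D_\varepsilon=\varepsilon D'\sqcup D''$ is a marking for small $\varepsilon>0$, where $\varepsilon$ acts by scaling $\ell$. Then
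\[
\langle\alpha_{D''}\cup\alpha_{D'}\rangle=\langle\alpha_{D''}\rangle\circ\langle\alpha_{D'}\rangle .
\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:kappa} 2), scaling does not change $\alpha_{D'}$. So by Proposition \ref{prop:compare}, the kernel of the left side is computed by the pseudocycle $\ev_{D_\varepsilon}$. As $\varepsilon\to0$, the marked family $(P,D_\varepsilon)$ degenerates to the union of $(P,D')$ and $(P,D'')$, with the section $\infty$ of the first identified with the section $0$ of the second.

Choose generic inhomogeneous terms on the two pieces which vanish near the node. Consider triples $(s,u',u'')$, where $u',u''$ are solutions of total class $A$ with $u'(\infty)=u''(0)$. By the proof of Lemma \ref{lem:dim}, with this additional matching condition, they form a $d$-manifold, and the configurations with bubbles have dimension at most $d-2$. Fix $\xi$ and put the conditions \eqref{eq:constraints} in general position. They are then satisfied by finitely many transversely cut out triples, and by no configuration with bubbles.

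The matching condition is the intersection with the diagonal of $S\times X$. By Proposition \ref{prop:compare}, applied to each piece, the weighted number of these triples is
\[
\sum_{A'+A''=A}\int_{S\times X^3}\mathrm{pr}_{23}^*K_{A''}(\alpha_{D''})\cup\mathrm{pr}_{12}^*K_{A'}(\alpha_{D'})\cup\mathrm{pr}_{13}^*\xi .
\]
This is the pairing of $\xi$ with the kernel of the composite. There are no further signs, since all relative dimensions over $S$ are even.

Now apply the gluing theorem \cite[Section 6]{RT1}, \cite[Chapter 10]{MS}, with the finite-dimensional parameter $s$, as in \cite{SW}. It states that a transversely cut out nodal solution deforms, for all small $\varepsilon$, to a unique nearby solution of the glued equation and the incidence conditions. That solution is transversely cut out and has the same sign. By Gromov compactness there are no other solutions for small $\varepsilon$, with or without bubbles. These properties persist under a small perturbation of the glued term to a regular one. The two counts therefore agree.
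\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Over $S_N$, take $D''=O$, labelled by $b_1$. Take for $D'$ the union of $r-1$ copies of $O$ scaled to distinct radii, labelled by $b_2,\dots,b_r$. Proposition \ref{prop:compose} and induction on $r$ give the second assertion.
\end{proof}

\subsection{Monomials and Gromov--Witten invariants}

\begin{lemma}\label{lem:degree}
Let $\alpha$ be a product of $r\geq0$ classes of the form $\kappa(b)$ or $\kappa_\infty(b)$. If $A\neq0$ and $N\geq r$, the coefficient of $q^At^N$ in $\langle\alpha\rangle$ vanishes. In particular,
\begin{equation}\label{eq:basic}
\langle1\rangle=\mathrm{id},\qquad\langle\kappa(b)\rangle=\langle\kappa_\infty(b)\rangle=b\,\star .
\end{equation}
\end{lemma}
\begin{proof}
Work over $S=\CP^N$. Then $\alpha=\alpha_D$ for a marking $D$ consisting of $r$ generic sections of $\ell$ or $\ell^{-1}$. By Proposition \ref{prop:compare}, the matrix entries of the coefficient in question are integrals over $\ev_D$ of classes pulled back from $X^{r+2}$. These classes have degree $d=2N+2n+2c_1(A)$.

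Let $Y\subset X^{r+2}$ be the compact set of tuples lying on the image of a genus zero stable $J$-holomorphic map of class $A$. By J1)--J3), it has dimension at most $2n+2c_1(A)+2r-2<d$. So every class of degree $d$ has a support disjoint from $Y$. For sufficiently small $\nu$, Gromov compactness shows that the decorated points of $\Mb$ map into any given neighbourhood of $Y$. The integrals therefore vanish.

The terms with $A=0$ were computed in section 3.4. For $r=1$, the $t^0$ coefficient is computed over a point, where it counts spheres with three fixed marked points. This is the quantum product.
\end{proof}

\begin{prop}\label{prop:GW}
For $r\geq1$ and classes $b_i$ of even degree, $\langle\kappa(b_1)\cdots\kappa(b_r)\rangle=G(b_1,\dots,b_r)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:degree}, it suffices to work over $S=\CP^{r-1}$. The homogeneous coordinates are sections of $\ell=\mathcal O(1)$ and form a marking $D$. By Proposition \ref{prop:compare}, the coefficient of $q^At^i$ in $(\langle\alpha_D\rangle x,y)$ is
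\begin{equation}\label{eq:coefficient}
\int_{\ev_D}t^{r-1-i}\times b_1\times\dots\times b_r\times x\times y .
\end{equation}

The open set of $S$ on which the $r+2$ special points are distinct is $M_{0,r+2}$. Its inclusion extends to Kapranov's morphism $f:\overline M_{0,r+2}\to S$ \cite{Kap}. This is covered by a map from the universal curve to $P$, which is an isomorphism on the component containing $\infty$ and contracts the other components. The cotangent line of $P$ along $\infty$ is $\ell$, so $f^*t=\psi$.

The invariants in \eqref{eq:G} are defined by the pseudocycle in $\overline M_{0,r+2}\times X^{r+2}$ associated with a generic inhomogeneous term on the universal curve \cite{RT2}. To compare them with \eqref{eq:coefficient}, put the conditions \eqref{eq:constraints} in general position. We may assume that the finite set $Z$ of their solutions lies over $M_{0,r+2}$. Pull back these conditions by $f$, and pull back $\nu$ to the universal curve.

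The pulled back term vanishes on the contracted components. So every stable solution for it gives a decorated point of $\Mb$. It follows that the only stable solutions satisfying the conditions are the transversely cut out points of $Z$. By compactness, their count is unchanged by a small generic perturbation of the term. Hence \eqref{eq:coefficient} equals $GW_A(b_1,\dots,b_r,x,y;\psi^{r-1-i})$.
\end{proof}

\subsection{The $p$-curvature}
\begin{proof}[Proof of Theorem \ref{thm:pcurv}]
Put $T_r=\langle\kappa(a)^r\rangle$. By Lemma \ref{lem:kappa} 4),
\[
T_{r+1}=\langle\kappa_\infty(a)\kappa(a)^r\rangle+t\,\partial_aT_r,
\]
where $\partial_a$ acts on the matrix entries. Apply Proposition \ref{prop:compose}, taking for $D'$ a collection of $r$ generic sections of $\ell$ and for $D''$ a generic section of $\ell^{-1}$. With \eqref{eq:basic}, this gives
\[
T_0=\mathrm{id},\qquad T_{r+1}=a\star T_r+t\,\partial_aT_r .
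\]
Thus $T_rx=\nabla_a^rx$ for all $x\in H^*(X)$. By \eqref{eq:St} and Lemma \ref{lem:kappa} 3),
\[
St(\kappa(a))=\kappa(a)^p-t^{p-1}\kappa(a)+t^{p-2}\theta\,\kappa(\beta a).
\]
Theorem \ref{thm:main} and \eqref{eq:basic} now give the asserted identity on $H^*(X)$.

It remains to note that both sides are $\Lambda$-linear. We have $\nabla_aq^A=q^A(\nabla_a+a(A)t)$, and the polynomial $z^p-t^{p-1}z$ is invariant under $z\mapsto z+kt$ for $k\in\F$. So $\nabla_a^p-t^{p-1}\nabla_a$ commutes with $q^A$.
\end{proof}

\begin{rmk}\label{rmk:flat}
The same argument recovers the covariant constancy theorem of \cite{SW}. Proposition \ref{prop:compose} gives
\[
\langle St(\kappa(b))\,\kappa(a)\rangle=Q\Sigma_b\circ(a\,\star),\qquad\langle\kappa_\infty(a)\,St(\kappa(b))\rangle=(a\,\star)\circ Q\Sigma_b .
\]
By Lemma \ref{lem:kappa} 4), their difference is $t\,\partial_aQ\Sigma_b$. In other words, $Q\Sigma_b$ commutes with $\nabla_a$.
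\end{rmk}

\subsection{Classes of higher degree}
\begin{proof}[Proof of Theorem \ref{thm:higher}]
By \eqref{eq:St}, $St(\kappa(b))\equiv\kappa(b)^p$ modulo $I$. So part 1) follows from Theorem \ref{thm:main} and Proposition \ref{prop:GW}.

For part 2), extend $\kappa$ and $\langle\cdot\rangle$ linearly, and $G$ multilinearly, over $\mathbf k$. By monotonicity, each $\langle\alpha\rangle$ involves only finitely many $A$, so we may set $q=1$. Write $e=\sum\lambda_ib_i$ with $\lambda_i\in\mathbf k$ and $b_i\in H^*(X)$ of even degree. Then $Q\Sigma_e=\langle\alpha\rangle$, where
\[
\alpha=\sum_i\lambda_i^p\,St(\kappa(b_i))=\kappa(e)^p+\zeta
\]
and $\zeta$ is a tautological class with coefficients in $I$. All terms have even degree and hence commute, so $\alpha^{p^j}=\kappa(e)^{p^{j+1}}+\zeta^{p^j}$. The operator $Q\Sigma_e$ is idempotent by \eqref{eq:cartan}. The second assertion of Theorem \ref{thm:main} and Proposition \ref{prop:GW} give
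\[
Q\Sigma_e=(Q\Sigma_e)^{p^j}=\langle\alpha^{p^j}\rangle\equiv G_{p^{j+1}}(e)\pmod{I^{p^j}}.\qedhere
\]
\end{proof}

\section{Case study: Fano complete intersections}
Let $X$ and $p$ be as in Theorem \ref{thm:ci}. We recall the quantum cohomology of $X$ in section 5.1, prove the theorem in section 5.2, and specialize to two quadrics in section 5.3.

\subsection{Quantum cohomology}
The integral cohomology of $X$ is torsion-free. Let $h$ be the hyperplane class. Since $p\nmid\deg X$, there is an orthogonal decomposition $H^*(X)=\Ha\oplus\Hp$, where $\Ha$ has basis $1,h,\dots,h^n$ and $\Hp\subset H^n(X)$. If $\Hp=0$, then $h$ generates the quantum cohomology and there is nothing to prove. So assume $\Hp\neq0$; in particular $\iota\leq n$.

By Picard--Lefschetz theory \cite[Chapters 2, 3]{Voi}, $\Hp$ is spanned by vanishing cycles $v$. The transformations $x\mapsto x\pm(x,v)v$ are induced by symplectomorphisms, and the vanishing cycles are conjugate up to sign under the monodromy group that they generate.

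\begin{lemma}\label{lem:schur}
Over $\F$ or $\mathbb C$, a linear map $\phi:\Hp\to H^*(X)$ commuting with monodromy is multiplication by a scalar.
\end{lemma}
\begin{proof}
For $\gamma\in\Hp$ and a vanishing cycle $v$, we have $(\gamma,v)\phi(v)=(\phi(\gamma),v)v$. Choosing $\gamma$ with $(\gamma,v)\neq0$ shows that $\phi(v)$ is a multiple of $v$. The multiple is the same for all $v$, by conjugacy.
\end{proof}

Put $\lambda=\prod d_i!$ if $\iota=1$, and $\lambda=0$ otherwise. Define
\[
\tilde h=h+\lambda q,\qquad\mathcal D=tq\partial_q+\tilde h\,\star,\qquad R(z)=\prod_i\Big(d_i\prod_{k=1}^{d_i-1}(d_iz+kt)\Big).
\]
The polynomial $R$ has degree $n+1-\iota$ and leading coefficient $L=\prod d_i^{d_i}$. Givental's mirror theorem \cite{Giv} gives the quantum differential equation
\begin{equation}\label{eq:qde}
\mathcal D^{n+1}1=q\,R(\mathcal D)1 .
\end{equation}
Both sides are integral, so this also holds mod $p$. The following facts are known, cf.\ \cite{CJ} for hypersurfaces. We include a proof.

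\begin{lemma}\label{lem:ring}
Over $\F$ or $\mathbb C$, the subspace $\Ha[q]$ is a subring for $\star$. It is generated by $q$ and $\tilde h$, with the single relation $\tilde h^{\star(n+1)}=Lq\,\tilde h^{\star(n+1-\iota)}$. Moreover, $\tilde h\star\Hp=0$.
\end{lemma}
\begin{proof}
The subspace $\Ha[q]$ is the monodromy invariant part, so it is a subring. The powers $\tilde h^{\star i}$, $0\leq i\leq n$, form a basis, and the relation is \eqref{eq:qde} at $t=0$.

It suffices to prove the last assertion over $\mathbb C$. By Lemma \ref{lem:schur}, $\tilde h\,\star$ acts on $\Hp$ by an element $\mu\in\mathbb C[q]$ of cohomological degree two. Since $|q|=2\iota$, it vanishes if $\iota>1$.

Suppose that $\iota=1$, and set $q=1$. The form $(\gamma\star\gamma',\gamma'')$ vanishes on $\Hp$. For odd $n$ this follows from parity. For even $n$, the monodromy group is infinite and Zariski dense in the orthogonal group of $\Hp$, which contains $-1$; see \cite[4.4]{Del} and \cite{Bea}. (The exceptions for $n\geq4$ are quadrics and intersections of two quadrics, which have $\iota>1$.) In both cases $\dim\Hp\geq2$.

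Thus $\gamma\star\gamma'$ lies in the $\mu$-eigenspace of $\tilde h\,\star$ on $\Ha$. If $\mu\neq0$, the relation shows that it is a multiple of $\tilde h^{\star n}$. Integrating over $X$ gives $\gamma\star\gamma'=(\gamma,\gamma')\tilde h^{\star n}/\deg X$. Associativity then gives $(\gamma,\gamma')\gamma''=(\gamma',\gamma'')\gamma$ for all primitive classes, contradicting $\dim\Hp\geq2$.
\end{proof}

\subsection{The computation of $QSt(\gamma)$}
Covariant constancy determines $QSt(\gamma)$ up to a polynomial in $q^p$. Theorem \ref{thm:pcurv} will show that this polynomial is constant.

\begin{proof}[Proof of Theorem \ref{thm:ci}]
\emph{Step 1: the differential equation.} The map $QSt$ is $\F$-linear by Theorem \ref{thm:main}, and it commutes with symplectomorphisms. By Lemma \ref{lem:schur}, $QSt(\gamma)=F\gamma$ for a polynomial $F$ independent of $\gamma\in\Hp$. It is homogeneous of even degree $n(p-1)$, so it does not involve $\theta$. Its $q^0$ term is nonzero and gives $St(\gamma)$. By homogeneity we may set $t=1$ and write $F=\sum f_kq^k$.

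The operator $Q\Sigma_\gamma$ commutes with $\mathcal D$ by Remark \ref{rmk:flat}, and $\mathcal D$ acts on $\Hp[q]$ as $q\partial_q$. Applying $Q\Sigma_\gamma$ to \eqref{eq:qde} therefore gives
\[
k^{n+1}f_k=R(k-1)f_{k-1}.
\]
The numbers $a_k=\prod_i(d_ik)!/(k!)^{N+1}$ satisfy the same recursion for $0<k<p$, with $a_0=1$. The coefficients of the recursion are $p$-periodic, so $f_{jp+k}=f_{jp}a_k$ for $0\leq k<p$. Hence
\[
F=g(q^p)\sum_{k=0}^{p-1}a_kq^k
\]
for a polynomial $g$ with $g(0)\neq0$. To prove \eqref{eq:ci}, we must show that $g$ is constant.

\emph{Step 2: an upper bound on Jordan blocks.} Suppose that $g(c)=0$ for some $c\in\overline{\mathbb F}_p^{\times}$. Reduce all operators modulo $q^p-c$, and set $\theta=0$. Then $\mathcal D$ acts on
\[
V=\Ha\otimes\overline{\mathbb F}_p[q]/(q^p-c).
\]
This space has dimension $p(n+1)$ and is generated by $1$ under $q$ and $\mathcal D$. Since $F$ is now zero, $Q\Sigma_\gamma$ vanishes on $V$ for every primitive $\gamma$.

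Choose $\gamma,\gamma'\in\Hp$ with $(\gamma,\gamma')\neq0$. Write $\gamma\star\gamma'=y+y'$ with $y\in\Ha[q]$ and $y'\in\Hp[q]$. By \eqref{eq:cartan}, the operator $Q\Sigma_y=\pm Q\Sigma_\gamma Q\Sigma_{\gamma'}-Q\Sigma_{y'}$ vanishes on $V$. The class $y$ is nonzero, has degree $2n$, and is annihilated by $\tilde h$. By Lemma \ref{lem:ring}, it is a nonzero scalar multiple of $\tilde h^{\star n}-Lq\,\tilde h^{\star(n-\iota)}$.

Jacobson's formula gives
\[
(\nabla_h+\lambda q)^p=\nabla_h^p+(\lambda q)^p+(q\partial_q)^{p-1}(\lambda q)=\nabla_h^p+\lambda q^p+\lambda q .
\]
So Theorem \ref{thm:pcurv} implies $Q\Sigma_{\tilde h}=\mathcal D^p-\mathcal D$. Using \eqref{eq:cartan} again, we find
\[
(\mathcal D^p-\mathcal D)^{n-\iota}\big((\mathcal D^p-\mathcal D)^\iota-Lc\big)=0\quad\text{on }V .
\]
As $Lc\neq0$, the Jordan blocks of $\mathcal D$ with eigenvalue zero have size at most $n-\iota$.

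\emph{Step 3: a larger Jordan block.} Regard $V$ as a module over $\overline{\mathbb F}_p[z]$, with $z$ acting as $\mathcal D$. It is generated by $v_k=q^k\cdot1$ for $0\leq k<p$. Put $v_p=cv_0$. Multiplying \eqref{eq:qde} by $q^k$ gives
\begin{equation}\label{eq:relations}
(z-k)^{n+1}v_k=R(z-k-1)v_{k+1},\qquad0\leq k<p .
\end{equation}
The polynomial $R$ splits over $\F$. So the determinant of this system is
\[
\prod_k(z-k)^{n+1}-c\prod_kR(z-k-1)=(z^p-z)^{n+1-\iota}\big((z^p-z)^\iota-Lc\big).
\]
Its degree equals $\dim V$, so \eqref{eq:relations} is a presentation of $V$. It vanishes to order $n+1-\iota$ at $z=0$. After localizing at $z=0$, the relations with $k\neq0$ express $v_{p-1},\dots,v_1$ in terms of $v_0$. The localization is therefore cyclic, and isomorphic to $\overline{\mathbb F}_p[z]/(z^{n+1-\iota})$. This contradicts Step 2 and proves \eqref{eq:ci}.

Finally, Theorem \ref{thm:pcurv} and \eqref{eq:cartan} determine $QSt$ on $\Ha$, so $QSt$ is now known on all classes. Its $q^0$ term is $St$. It therefore takes a basis of $H^*(X)$ to a basis, after inverting $t$ and completing in $q$. The relation $Q\Sigma_b(QSt(b'))=\pm QSt(b\star b')$ from \eqref{eq:cartan} then determines every $Q\Sigma_b$.
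\end{proof}

\subsection{The intersection of two quadrics in $\CP^5$}
Here $n=3$, $\iota=2$ and $a_k=((2k)!)^2/(k!)^6$. Put $m=(p-1)/2$. In $\F$ we have $a_k=0$ for $m<k<p$, and Wilson's theorem gives $a_m=(-1)^{m+1}$. The recursion gives
\[
\frac{a_{m-i}}{a_{m-i+1}}=\frac{(2i-1)^4}{256\,i^2},\qquad1\leq i\leq m .
\]
The bracket in \eqref{eq:ci} is even in $t$, so it does not depend on the sign convention for $t$. In the normalization of \cite{Che1}, one has $St(\gamma)=(-1)^m(m!)^3t^{3m}\gamma=-m!\,t^{3m}\gamma$. Setting $q=1$, we obtain for every odd prime $p$ and every $\gamma\in H^3(X;\F)$
\begin{align}
QSt(\gamma)&=(-1)^m\,m!\,t^m\sum_{j=0}^m\frac{((2j-1)!!)^4}{256^j(j!)^2}\,t^{2j}\,\gamma\nonumber\\
&=(-1)^m\,m!\,t^m\Big(1+\frac1{256}t^2+\frac{81}{262144}t^4+\cdots\Big)\gamma .
\end{align}
The second line is the formula that \cite[Proposition 5.3]{Che1} derives from a conjectural equivalence with the Fukaya category of a genus two surface.

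\end{document}
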